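\documentclass[10pt]{article}
\usepackage[a4paper, margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Rbb{\mathbb{R}}
\newcommand\pa{\partial}
\newcommand\al{\alpha}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\nd{\nabla_{\!\delta}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Rcal{\mathcal{R}}
\newcommand\ef{\mathfrak{e}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}

\title{Global solutions and stable singularities for the free boundary Euler equations with corners of nonconstant angle}
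\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the whole future of two open classes of planar drops of ideal fluid with corners or cusps. Thin drops that are being stretched exist for all positive times, and their corners close like $t^{-2}$. Drops with an opening corner of nearly $90^\circ$ survive until the time $T$ at which the angle reaches $90^\circ$. The velocity gradient then blows up at that corner, and only there, like $(T-t)^{-1/3}$. No symmetry or analyticity is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

A drop of ideal fluid in vacuum is described by a bounded domain $\Omega(t)\subset\Rbb^2$, a velocity $v$ and a pressure $p$ satisfying
\begin{subequations}\label{euler}
\begin{align}
\pa_tv+(v\cdot\nabla)v=-\nabla p,\quad \nabla\cdot v=\nabla^\perp\cdot v=0\quad&\text{in }\Omega(t),\\
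p=0\quad&\text{on }\pa\Omega(t),
\end{align}
\end{subequations}
where $\pa\Omega(t)$ moves with the fluid. Uniform gravity can be added by passing to a freely falling frame.

For smooth interfaces, local wellposedness is well understood \cite{Wu97,Li,IPTT}. Small localized gravity waves on an infinite ocean disperse and are global \cite{IP,AD}, while large solutions may end in a splash \cite{CCFGG}. For bounded drops there are explicit global solutions, the affine motions \cite{Si,LP}, whose compressible counterparts were shown to be stable in \cite{HJ}.

Our subject is interfaces with crests, that is, corners or outward cusps. Kinsey and Wu \cite{KW} and Wu \cite{Wu19} developed a local theory for a class of crests that Agrawal \cite{Ag} proved to be rigid. C\'ordoba, Enciso and Grubic \cite{CEG1} constructed, for short times, symmetric solutions whose corner angle changes. In \cite{CEG2} they removed the symmetry and found that the angle and the velocity gradient at the corner obey a closed system of ODEs. This system also governs the infinite wedges of Longuet-Higgins \cite{LH}. It allows two generic fates: the corner closes as $t\to\infty$, or it opens to $90^\circ$ in finite time.

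The ODEs hold only while the solution exists, and the question is whether a drop lives long enough to meet either fate. To our knowledge, no drop with a nonrigid corner was known to exist for all positive times. The breakdown theorem of \cite{CEG2}, like the one for rigid crests in \cite{Ag2}, is proved by contradiction. It leaves open that the solution self-intersects or loses regularity earlier, at an unknown place and rate. Liu and Pego \cite{LP} point out that it is unclear whether the right angle singularity of the explicit hyperbolic flows matters for any flow of finite energy. (With surface tension, self-similar corner formation was recently established in \cite{CCGGP}, by a different mechanism.)

We show that both fates occur, for open sets of data. The precise statements are Theorems~\ref{T.global} and~\ref{T.blowup}.

\begin{theorem}\label{T.1}
A sufficiently thin drop that lies along a graph, ends in two corners or cusps, and has horizontal velocity increasing along its length, evolves for all positive times without self-intersecting. The graph need not be close to a line, nor the velocity close to an affine field. Cusps remain cusps, and the angle of each corner is asymptotic to an explicit positive multiple of $t^{-2}$.
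\end{theorem}

\begin{theorem}\label{T.2}
Suppose that a drop is being compressed along the bisector of a corner whose angle is sufficiently close to, and less than, $90^\circ$. Then the solution exists exactly until the time $T$ at which that angle reaches $90^\circ$. The interface does not self-intersect, $\nabla v$ stays bounded away from the corner, and
$$\|\nabla v(t)\|_{L^\infty}\sim(T-t)^{-1/3}.$$
\end{theorem}

\begin{remark}
In Theorem~\ref{T.2} one has $\int_0^T\|\nabla v\|_{L^\infty}dt<\infty$. Thus there is no continuation criterion of Beale--Kato--Majda type in terms of $\nabla v$ for nonrigid corners. The pressure Hessian grows like $(T-t)^{-4/3}$, which is not integrable.
\end{remark}

Let us describe the proofs. As in \cite{KW,Wu19} we use a conformal map, but we take a strip as the reference domain and send the crests to its ends. In scale invariant unknowns the degenerate Rayleigh--Taylor condition of \cite{CEG1} becomes nondegenerate. We prove one energy estimate, at a high order $N$, that is uniform in the width of the strip. In both theorems it yields polynomial growth with an exponent independent of $N$. Interpolation then makes the loss of derivatives in the pointwise equations harmless. This way of coupling high and low norms is taken from work on Big Bang singularities \cite{FRS}.

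The pointwise analysis differs in the two cases. A thin drop moves almost freely. Near $90^\circ$, the pressure at a given distance from the corner collects contributions from a growing number of larger scales, which is reminiscent of Elgindi's model for the Euler equations \cite{El}. A slight excess of angle over many scales would make the pressure exponentially large before time $T$. We exclude this by a one-sided comparison with the infinite wedge.

The paper is organized as follows. Section~\ref{S.prelim} contains the formulation and Section~\ref{S.ell} the elliptic estimates. In Section~\ref{S.local} we prove the energy estimate and the local theory that we need. Sections~\ref{S.global} and~\ref{S.blowup} are devoted to the two theorems. Only standard elliptic and parabolic theory is used without proof.

\section{Preliminaries}\label{S.prelim}

\subsection{Equations on a strip}

Let $\de(t)\in(0,1]$ be a smooth function, which we are free to choose. We write the points of the strip $|\Im w|\le\de$ as $w=\al+i\de y$, with $|y|\le1$, and set
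$$\rho:=1-y^2,\qquad \pa:=\de\pa_w,\qquad \nd:=(\de\pa_\al,\pa_y),\qquad \Delta_\de:=4\pa\bar\pa,\qquad |f|_k:=\sum_{j\le k}\sup|\pa_\al^jf|.$$
Integrals are taken with respect to $d\al\,dy$. Let $Z$ map the strip conformally onto $\Omega(t)$ and let $W:=\bar v\circ Z$. Our unknowns are the holomorphic functions
$$L:=\log Z_w,\qquad F:=W_w/Z_w,$$
so $F$ is the complex velocity gradient. We also write
$$\theta:=\Im L,\qquad \la:=\pa L=\de L_w,\qquad G:=\bar Fe^{-2i\theta}.$$

We call $(L,F)$ \emph{admissible} if $|\theta|_k$, $|L_w|_k$ and $|\log F|_k$ are finite for all $k$ and, for some $\ell>0$,
\be\label{acute}
\mu:=\frac\pi2-\frac{2\de}{\ell}\sup_{\al\in\Rbb}|\Re L(\al+\ell)-\Re L(\al)|>0 .
\ee
Then
\be\label{growth}
e^{2\Re L(w')-2\Re L(w)}\le Ce^{(\pi/2-\mu)|\al-\al'|/\de}.
\ee
An admissible pair is a \emph{crested drop} if $\sup|\theta|<\pi/2$, $Z_w$ is integrable on $\Rbb$, and $L_w$, $F$, $\theta$ have limits at both ends of $\Rbb$. Since $\Re Z_w>0$ on a convex set, $Z$ is then injective. Its image is bounded by two graphs meeting at two crests, of angles $\Theta_\pm=2\de|L_w(\pm\infty)|\in[0,\pi/2)$. A zero angle corresponds to a cusp.

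With $e_n(y):=\sin(n\pi(y+1)/2)$, the Dirichlet Green function of $-\Delta_\de$ is
\be\label{green}
\Gcal(w,w')=\sum_{n\ge1}\frac{e^{-n\pi|\al-\al'|/2\de}}{n\pi\de}\,e_n(y)e_n(y').
\ee
It satisfies the standard bounds
\be\label{greenb}
\Gcal\gtrsim\de^{-1}\rho(y)\rho(y')e^{-\pi|\al-\al'|/2\de},\qquad
\int_{|\al'-\al_1|<\de}\Gcal\,d\al'dy'\lesssim\rho(y)e^{-\pi|\al-\al_1|/2\de}.
\ee
For an admissible pair we define
\be\label{Pc}
P(w):=2\int\Gcal(w,w')|F(w')|^2e^{2\Re L(w')-2\Re L(w)},\qquad c:=4\int\Gcal\,\Im(G\la).
\ee
These are the bounded solutions, vanishing at $y=\pm1$, of
\be\label{elliptic}
\Lcal P:=(\bar\pa+\bar\la)(\pa+\la)P=-\tfrac12|F|^2,\qquad \Delta_\de c=-4\Im(G\la).
\ee
Since $\pa G=-G\la$, the second equation is the compatibility condition for the existence of a function $\chi$ with $\chi_{\bar w}=G$ and $\Im\chi=\de'y+\de c$. It satisfies
\be\label{chi}
\chi_w=\bar G+\de'/\de+2i\pa c,\qquad \chi_\al=\chi_w+G,\qquad \chi_y=i\de(\chi_\al-2G).
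\ee
We fix its real additive constant by $\int_{|\al|<1}\Re\chi=0$. In the variables $(\al,y)$ the material derivative is $D_t:=\pa_t+\Re\chi\,\pa_\al+c\,\pa_y$. On holomorphic functions it equals $\pa_t|_w+\chi\pa_w$. Its integral curves will be called trajectories. The evolution equations are
\be\label{sys}
D_tL=-\chi_w,\qquad D_tF=-2e^{-2i\theta}\pa V,\qquad V:=(\pa+\la)P .
\ee
By a solution we mean a smooth solution of \eqref{sys} that is admissible, uniformly on compact time intervals. Uniqueness always refers to this class.

To see that \eqref{sys} expresses \eqref{euler}, take primitives $Z$, $W$ of $e^L$, $Fe^L$ and put $p:=\de^2|Z_w|^2P$. Then $p_{w\bar w}=-|W_w|^2/2$. The equations $D_tZ=v$ and $D_tv=-\nabla p$ read
$$Z_t=\overline W-\chi Z_w,\qquad W_t=-2p_w/Z_w-\chi W_w .$$
Both right-hand sides are holomorphic, because $\chi_{\bar w}=\overline{W_w}/Z_w$. Differentiating them in $w$ gives \eqref{sys}. Conversely, they follow from \eqref{sys} once the two constants of integration are chosen to satisfy them at $w=0$. The boundary moves with the fluid because $c=0$ there.

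On $y=\pm1$ we have $G=v_\al/Z_\al$ and $D_tv=-i\de P_yZ_\al$. Hence
\be\label{bdry}
D_tL=G-\chi_\al,\qquad D_t\theta=\Im G,\qquad D_tG=-G^2-i\de(P_{\al y}+L_\al P_y)\qquad\text{on }y=\pm1 .
\ee
Different choices of $\de(t)$, or of the constant in $\chi$, are related by time-dependent real affine changes of $w$.

\subsection{Wedges}

The simplest solutions have $F=F_*(t)$, $\la=-\Theta(t)/2$ and $\theta=\theta_*(t)-\Theta(t)y/2$. They describe an infinite wedge of angle $\Theta$ with its tip at $\al=+\infty$. Here $P=2|F_*|^2\Theta^{-2}(\cos\Theta y/\cos\Theta-1)$. With $f:=F_*e^{2i\theta_*}$, equations \eqref{sys} and \eqref{bdry} reduce to the system of \cite{LH,CEG2}:
\be\label{ode}
\Theta'=-2\Re f\sin\Theta,\qquad \theta_*'=-\Im f\cos\Theta,\qquad F_*'=-\frac{e^{-2i\theta_*}|F_*|^2}{\cos\Theta}.
\ee
The value $\Theta=0$ is preserved. For $\Theta>0$ there are two first integrals,
\be\label{integrals}
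I_1=|F_*|^2/\tan\Theta,\qquad I_2=\Im f/\sin\Theta ,
\ee
and $(\Theta')^2=2\sin^2\Theta\tan\Theta\,(2I_1-I_2^2\sin2\Theta)$. Unless $I_2^2=2I_1$, the angle therefore either tends to $0$ as $t\to\infty$ or reaches $\pi/2$ in finite time.

\subsection{Weighted spaces}

A \emph{weight} is a function $m(\al,t)$, bounded below by a positive constant, with $|\pa_\al\log m|\le1/4$. With $Q_\al:=[\al-1,\al+1]\times[-1,1]$ we set
$$\|f\|:=\sup_{\al}m(\al)^{-1}\|f\|_{L^2(Q_\al)},\qquad \|f\|_n:=\sum_{j=1}^n\|\pa_\al^jf\|.$$
Note that the sum starts at $j=1$. The Gagliardo--Nirenberg inequalities in $\al$ give
\be\label{moser}
\begin{aligned}
\|fg\|_n&\lesssim_n|f|_0\|g\|_n+|g|_0\|f\|_n,\\
\|\pa_\al^if\,\pa_\al^{n-i}g\|&\lesssim_n|f_\al|_0\|g\|_{n-1}+|g_\al|_0\|f\|_{n-1}\qquad(0<i<n),
\end{aligned}
\ee
and the analogous bounds for compositions. We call \emph{middle terms} those terms of an expansion of $\pa_\al^n$ in which the derivatives do not all fall on one factor. They are estimated by the second line. We also use the interior estimate for holomorphic functions and Hardy's inequality:
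\be\label{hardy}
\|\rho\,\pa f\|\lesssim\|f\|\quad\text{if }\bar\pa f=0,\qquad\qquad \|q/\rho\|\lesssim\|q_y\|\quad\text{if }q|_{y=\pm1}=0 .
\ee
None of these constants depends on $\de$ or $m$.

\section{Elliptic estimates on the strip}\label{S.ell}

\begin{lemma}\label{L.lap}
Let $q$ vanish at $y=\pm1$ and grow at most polynomially. Then, uniformly in $\de$,
$$\|\nd^{\le2}q\|\lesssim\|\Delta_\de q\|,\qquad \|\nd q\|\lesssim\|\rho\Delta_\de q\|,\qquad
\|\sqrt\rho\,\nd^2q\|_{L^2(Q_j)}\lesssim\sum_{l\in\mathbb Z}e^{-|j-l|}\|\sqrt\rho\,\Delta_\de q\|_{L^2(Q_l)}.$$
\end{lemma}

\begin{proof}
If $\Delta_\de q$ has compact support, integration by parts gives
$$\int|\nd^2q|^2=\int(\Delta_\de q)^2,\quad \int|\nd q|^2=-\int q\Delta_\de q,\quad \int\rho|\nd^2q|^2+2\de^2\int q_\al^2=\int\rho(\Delta_\de q)^2 .$$
With the Poincar\'e and Hardy inequalities, these give the three estimates in $L^2$ of the strip. In general, split $\Delta_\de q$ into pieces supported in the boxes $Q_l$. The $L^2$ estimates handle $|j-l|\le3$. For the other pieces, \eqref{green} gives $|\nd^{\le2}\Gcal|\lesssim\rho(y')e^{-|j-l|}$ on $Q_j\times Q_l$. This factor is summable against the weight.
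\end{proof}

In the rest of this section we assume that, for some $K,B,\Pi\ge1$,
\be\label{H1}
|\theta|_3+|L_w|_3\le K,\qquad |F|_3\le KB,\qquad B^4+|P|_0\le K\Pi .
\ee
Implicit constants may depend on $K$, but not on $B$, $\Pi$, $\de$ or $m$.

\begin{lemma}\label{L.Pc}
We have $|\nd^{\le2}c|_2\lesssim\de B$ and $|\nd^{\le2}P|_2\lesssim\Pi$. For $n\ge1$,
$$\|\nd^{\le2}c\|_n\lesssim_n\de\|F\|_n+\de B\|\theta\|_n+B\|\la\|_n,\qquad
\|\nd^{\le2}P\|_n\lesssim_nB\|F\|_n+\Pi\|\la\|_n+\|P\|_1 .$$
\end{lemma}

\begin{proof}
For $c$, apply Schauder estimates in the variables $(\al/\de,y)$, or Lemma~\ref{L.lap} and \eqref{moser}, to the $\al$-derivatives of \eqref{elliptic}. For $P$ we write
$$\tfrac14\Delta_\de P=-\tfrac12|F|^2-2\Re(\la\bar\pa P)-|\la|^2P .$$
As $|\la|_3\lesssim\de$, we get
$$\|\nd^{\le2}P\|_n\lesssim_nB\|F\|_n+\Pi\|\la\|_n+\de\|\nd^{\le1}P\|_n.$$
For $n\ge2$ the last term is bounded by $\|\nd^{\le2}P\|_{n-1}$, since $\de\pa_\al$ is a component of $\nd$. For $n=1$ we use $\|\nd f\|\le\varepsilon\|\nd^2f\|+C_\varepsilon\|f\|$. The same induction in H\"older norms, starting from the local Schauder estimate and $|P|_0\lesssim\Pi$, gives the pointwise bound.
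\end{proof}

\begin{lemma}\label{L.RT}
Suppose in addition that $B$, $|1/F|_0$, $|D_tF|_0$ and $|D_t\la|_0$ are bounded. Then $P\sim\rho$ and $|D_tP|\lesssim\rho$. The constants depend only on these bounds, on $K$ and on the constants in \eqref{growth}.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{growth}, \eqref{greenb} and \eqref{Pc}. Next,
\be\label{comm}
D_t\pa=\pa D_t-(\bar G+2i\pa c)\pa-\bar G\bar\pa ,
\ee
so $\Lcal(D_tP)$ is bounded by Lemma~\ref{L.Pc}. The function $D_tP$ vanishes at $y=\pm1$, and differentiating \eqref{Pc} shows that it grows at most polynomially. It is therefore represented by the kernel in \eqref{Pc}, and the second claim follows like the first.
\end{proof}

\section{The local existence theorem}\label{S.local}

\subsection{The a priori energy estimate}

Fix $N\ge12$ and write $\dot f:=\pa_\al^Nf$. Let $\phi\ge0$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The energy and its lower-order companion are
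\begin{align*}
E&:=\sup_{\al_0}\,m(\al_0)^{-2}\int\phi(\al-\al_0)\big(|\dot F|^2+2P|\dot\la|^2+\Pi|\dot L|^2\big),\\
E_l&:=\|F\|_1+\|\theta\|_1+\|L_w\|_1+\|P\|_1 .
\end{align*}
We let $B$ and $\Pi$ depend on time. Besides \eqref{H1} we assume, for all $w,w'$ and some $\beta(t)\ge0$, that
\be\label{H2}
\frac P\rho(w)\le KB^2e^{|\al-\al'|/2}\,\frac P\rho(w'),\qquad D_tP\le\beta P,\qquad\Pi'\le\beta\Pi,\qquad\frac d{dt}\log m(\al_0(t),t)\ge-\beta .
\ee
Here $\al_0(t)$ is any solution of $\al_0'=\Re\chi(\al_0,t)$.

\begin{proposition}\label{P.energy}
A solution satisfying \eqref{H1} and \eqref{H2} obeys
$$E(t)\le E(t_0)+\int_{t_0}^t\Big[\Big(C\big(\sqrt\Pi+\beta\big)+C_N\big(\de\sqrt\Pi+|\chi_\al|_0\big)\Big)E+C_N\Pi^2E_l^2\Big]dt',$$
where $C$ depends only on $K$, and $C_N$ only on $K$ and $N$.
\end{proposition}

\begin{proof}
Let $X:=E^{1/2}$. By \eqref{hardy},
$$\|\dot F\|+\|\sqrt P\dot\la\|+\sqrt\Pi\big(\|\dot L\|+\|\rho\dot\la\|\big)\lesssim X .$$
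We collect the lower-order quantities in
$$\Rcal:=\de X+\|F\|_{N-1}+\sqrt\Pi\big(\|\theta\|_{N-1}+\|L_w\|_{N-2}\big)+\|P\|_1 .$$
Interpolation gives $\Rcal\le(\de+\varepsilon)X+C_{N,\varepsilon}\sqrt\Pi\,E_l$ for every $\varepsilon>0$. Recall that $B^2\lesssim\sqrt\Pi$, $\pa F=\de F_\al$ and $2i\pa\theta=\la$. Lemma~\ref{L.Pc} and \eqref{chi} then yield
\be\label{lower}
\de\|F\|_N+\sqrt\Pi\big(\de\|\theta\|_N+\|\la\|_{N-1}\big)+\|\nd^{\le1}\chi_\al\|_{N-1}+\Pi^{-1/2}\|\nd^{\le2}P\|_{N-1}\lesssim_N\Rcal .
\ee
Let $Y$ stand for a quantity of the form $C\sqrt\Pi X+C_N(\sqrt\Pi\,\Rcal+|\chi_\al|_0X)$.

\smallskip
\emph{The equation for $\dot L$.} For holomorphic $f$ we have $[\pa_\al,D_t]f=\chi_\al f_w$. Differentiating the first equation in \eqref{sys} gives
$$D_t\dot L=-e^{2i\theta}\dot F+R_1,\qquad R_1=-2i\bar G\dot\theta-2i\pa\dot c-N\chi_\al\dot L+R_1' .$$
Here $R_1'$ consists of the middle terms of $\pa_\al^N(Fe^{2i\theta})$ and of multiples of $\pa_\al^{j-1}\chi_\al\,\pa_\al^{N-j}L_w$ with $2\le j\le N$. By \eqref{moser} and \eqref{lower}, $\|R_1'\|+\|\pa R_1'\|\lesssim_N\Rcal$.

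Split $\dot c=c_1+c_2$, where $c_1$ is the Dirichlet solution of $\Delta_\de c_1=-4\Im(G\dot\la)$. Lemma~\ref{L.lap} and the first condition in \eqref{H2} give
$$\|\nd^{\le2}c_2\|\lesssim_N\Rcal,\qquad\|\nd c_1\|\lesssim B\|\rho\dot\la\|,\qquad\|\sqrt P\,\nd^2c_1\|\lesssim B^2\|\sqrt P\dot\la\| .$$
Hence $\sqrt\Pi\|R_1\|+\|\sqrt P\,\pa R_1\|\le Y$.

\smallskip
\emph{The equation for $\dot F$.} We use the good unknown $q:=\dot P+2P\Re\dot L$, which vanishes at $y=\pm1$. Since $\pa(2\Re\dot L)=\dot\la$,
\be\label{Vdot}
\dot V=(\pa+\la)q-2V\Re\dot L+V',
\ee
where $V'$ is the sum of the middle terms of $\pa_\al^N(\la P)$. We have $\|\nd^{\le1}V'\|\lesssim_N\sqrt\Pi\,\Rcal$. Indeed, when the extra derivative falls on $\la$ we apply \eqref{moser} to $\rho\,\pa\la$ and $P/\rho$ and use \eqref{hardy}.

Now apply $\pa_\al^N$ to $(\bar\pa+\bar\la)V=-|F|^2/2$ and insert \eqref{Vdot}. The two terms containing $\overline{\dot\la}\,V$ cancel, and
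$$\Lcal q=-\Re(\bar F\dot F)-|F|^2\Re\dot L+R',\qquad\|R'\|\lesssim_N\sqrt\Pi\,\Rcal .$$
Lemma~\ref{L.lap} and interpolation give $\|\nd^{\le2}q\|\lesssim\|\Lcal q\|+\de\|q\|$. Also $\de\|q\|\lesssim_N\sqrt\Pi\,\Rcal$ by \eqref{lower}, so $\|\nd^{\le2}q\|\le Y$. By \eqref{Vdot},
$$\pa\dot V=-\dot\la\,\pa P-\la P\dot\la-2\pa V\Re\dot L+\pa(\pa+\la)q+\pa V' ,$$
and every term but the first has norm at most $Y$. The same holds for the remaining terms of $\pa_\al^N(e^{-2i\theta}\pa V)$, because $\|\pa V\|_{N-1}\lesssim_N\sqrt\Pi\,\Rcal$, and for $[\pa_\al^N,D_t]F$. Therefore
$$D_t\dot F=2e^{-2i\theta}\dot\la\,\pa P+R_2,\qquad\|R_2\|\le Y .$$

\smallskip
\emph{The cancellation.} We differentiate the expression in the definition of $E$ along $\al_0(t)$, using \eqref{comm} for $D_t\dot\la$. The two leading terms are
$$4\Re\int\phi\,e^{-2i\theta}\,\overline{\dot F}\,\dot\la\,\pa P-4\Re\int\phi P\,\overline{\dot\la}\,\pa\big(e^{2i\theta}\dot F\big).$$
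We integrate the second by parts. Since $P=0$ on the boundary, $\pa\overline{\dot\la}=0$ and $\pa+\bar\pa=\de\pa_\al$, the sum equals
$$4\Re\int\big(\de\phi P_\al+P\bar\pa\phi\big)e^{-2i\theta}\,\overline{\dot F}\,\dot\la .$$
The bracket is $O(\Pi\rho)$. After division by $m(\al_0)^2$ the integral is thus $O(\Pi\|\rho\dot\la\|\|\dot F\|)=O(\sqrt\Pi E)$.

The term $\Pi\,\overline{\dot L}e^{2i\theta}\dot F$ contributes $O(\sqrt\Pi E)$, and $R_1$, $R_2$ contribute $O(XY)$. The commutator \eqref{comm}, the derivative $D_t\phi$ and the divergence $\Re\chi_\al+c_y$ contribute $O((B+|\chi_\al|_0)E)$. The derivatives of $P$, $\Pi$ and $m$ contribute at most $C\beta E$. We integrate in time, take the supremum over $\al_0$, and choose $\varepsilon$ small in terms of $N$.
\end{proof}

\subsection{Regularization, existence and uniqueness}

\begin{theorem}\label{T.local}
Every admissible pair is the initial value of a unique solution. Its time of existence is bounded below in terms of $\de$, $\ell$, $\mu$ and $|\theta|_{13}+|L_w|_{13}+|\log F|_{13}$.
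\end{theorem}

\begin{proof}
\emph{Periodic data.} Let $\phi_n$ be the convolution of the indicator of $[-n/2,n/2]$ with the Gaussian density of variance $n$. It is entire. On $\Rbb$ its translates by multiples of $n$ form a nonnegative partition of unity with derivatives $O(n^{-1/2})$. Write $L=L_1+iL_2$, with $L_1$, $L_2$ holomorphic and real on $\Rbb$. Apply the operation $f\mapsto\sum_k(\phi_nf)(\cdot-kn)$ to $L_{1w}$, $L_2$ and $\log F$. This gives data with $L_w$, $\theta$, $F$ periodic, which converge locally to the given data. They are uniformly admissible for large $n$. Indeed, the averages of $\Re L_\al$ in \eqref{acute} are convex combinations of the original ones, up to $O(n^{-1/2})$.

\emph{Viscosity.} For periodic data, add $\nu L_{ww}$ and $\nu F_{ww}$ to the right-hand sides of \eqref{sys}, and determine $\de'$ by requiring $\chi$ to be periodic. The time derivatives remain holomorphic. A periodic holomorphic function is determined by the mean of its two boundary values, which is an arbitrary periodic function of $\al$. For these means and $\de$ we obtain a semilinear heat system. By \eqref{bdry} and elliptic regularity, its nonlinearity is locally Lipschitz from $H^s$ to $H^{s-1}$ for large $s$. It therefore has a smooth solution for as long as these norms stay bounded and $\mu$ stays positive. Rescaling $w$, we regard it as a solution on the initial strip, with time-dependent period and viscosity.

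\emph{Uniform bounds.} Take $m=1$ and $B$, $\Pi$, $\beta$ constant. Condition \eqref{H2} follows from Lemma~\ref{L.RT}. In Proposition~\ref{P.energy} the viscosity adds negative terms and terms containing $\nu\phi_{\al\al}$ or $\nu(\phi P)_{\al\al}$. The latter are $O(E)$, since $|P_\al|+|P_{\al\al}|\lesssim\rho\lesssim P$. For $N=12$, the energy and the low norms bound the material derivatives of $\pa_\al^j(\theta,L_w,\log F)$ for $j\le3$. They therefore bound the rate of change of the low norms and of $\mu$. A continuity argument gives uniform bounds for a time independent of $n$ and $\nu$. The inequality is linear in $E$, so all higher derivatives are bounded on the same interval. We let $\nu\to0$ and $n\to\infty$, using the Arzel\`a--Ascoli theorem and dominated convergence in \eqref{Pc}.

\emph{Uniqueness.} Let $(\hat L,\hat F)$ be a second solution, and let dots now denote differences, $\dot f:=f-\hat f$. These grow at most linearly in $\al$. Take $m=e^{\gamma(t)|\al|}$ with $\gamma(t)=\gamma_0e^{C(t-t_0)}$. Since $|\chi|\lesssim1+|\al|$, \eqref{H2} holds for large $C$. We choose $\gamma_0$ so small that $\gamma<\min(1/4,\hat\mu/2)$. With $q:=\dot P+2P\Re\dot L$ one finds
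$$\dot V=(\pa+\hat\la)q-2\Re\dot L\,(\pa+\hat\la)P,\qquad
\hat\Lcal q=2\Re\dot L\,\hat\Lcal P-P|\dot\la|^2-\tfrac12\big(|F|^2-|\hat F|^2\big).$$
The function $\dot\la$ is bounded, and the kernel in \eqref{Pc} decays faster than $m$ grows. Hence $\|\nd^{\le2}q\|\lesssim\|\dot F\|+\|\dot L\|$. The same bound holds for $\nd\dot\chi$ by \eqref{chi} and Lemma~\ref{L.lap}. It then holds for $\dot\chi$, by integration from $Q_0$ against the growing weight. The differences thus satisfy the two equations in the proof of Proposition~\ref{P.energy}, with $\|R_1\|+\|\sqrt P\pa R_1\|+\|R_2\|\lesssim X$. The same cancellation gives $E(t)\lesssim\int_{t_0}^tE$, so $E=0$.
\end{proof}

\begin{corollary}\label{C.crest}
A solution that starts as a crested drop remains one for as long as $\sup|\theta|<\pi/2$. Its limits at $\al=+\infty$ solve \eqref{ode}, and the same holds at the other crest after reversing $w$.
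\end{corollary}

\begin{proof}
Arclength on the boundary changes at the bounded relative rate $\Re G$, so $Z_w$ stays integrable. Recenter the solution along curves $\al_n(t)\to+\infty$ that move with the mean of $\Re\chi$ over $Q_{\al_n}$, and subtract a real constant from $L$. Every subsequential limit is a solution with wedge data. By uniqueness it is the wedge solution.
\end{proof}

\section{The global existence theorem}\label{S.global}

In this section the initial time is $t=1$ and $\de(t):=\de_0t^{-2}$. We denote by $F_\pm$ the limits of $F$ at the crests.

\begin{theorem}\label{T.global}
Let $(K_k)_{k\ge0}$ be a sequence of constants, $K_k\ge1$. There is $\de_*>0$, depending on finitely many of them, with the following property. Suppose that a crested drop on a strip with $\de_0\le\de_*$ satisfies
\be\label{data1}
|L_w|_k+|\log F|_k\le K_k\quad(k\ge0),\qquad|\arg Z_w|,\ |\arg W_w|\le\frac\pi2-\frac1{K_0}.
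\ee
Then the solution exists and is a crested drop for all $t\ge1$. Moreover $|\nabla v|\sim t^{-1}$ everywhere in the drop, the perimeter grows linearly, and
$$\lim_{t\to\infty}t^2\,\Theta_\pm(t)=\frac{\tan\Theta_\pm(1)}{|F_\pm(1)|^2}.$$
\end{theorem}

\begin{remark}
For example, take $Z=a(\tanh w)$ and $W=b(\tanh w)$, where $a$, $b$ are any functions holomorphic near $[-1,1]$ with $\Re a'>0$ and $\Re b'>0$ there. This is a thin lens around the curve $a([-1,1])$, with two corners of angle $4\de_0$. Replacing $\tanh w$ by $\frac2\pi\arctan w$ gives two cusps. After enlarging the $K_k$, condition \eqref{data1} is stable under perturbations that are small in finitely many of these norms.
\end{remark}

\begin{proof}
We assume on an interval $[1,t_1]$ that
\be\label{boot1}
|\theta|_3+|L_w|_3+|tF|_3+|1/(tF)|_0\le K,
\ee
and improve this bound. We shall choose $K$ first, then $N$, and finally $\de_*$. If $\de_*K$ is small, \eqref{acute} holds with $\mu\ge\pi/4$ and $\ell=\de$. Rescaling time in Lemmas~\ref{L.Pc} and~\ref{L.RT} gives
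$$t^2P\sim\rho,\qquad|t^2\nd^{\le2}P|_2\lesssim_K1,\qquad|t\nd^{\le2}c|_2\lesssim_K\de,\qquad t|D_tP|\lesssim_KP .$$
On the boundary put $\Gamma:=1/G-t$. By \eqref{chi} and \eqref{bdry},
\be\label{free}
D_t\Gamma=i\de G^{-2}(P_{\al y}+L_\al P_y),\qquad\chi_\al=2\Re\Big(\frac1{t+\Gamma}-\frac1t\Big)+c_y,\qquad D_tL=\frac1{t+\Gamma}-\chi_\al .
\ee
Thus $|D_t\Gamma|\lesssim_K\de_0t^{-2}$. Let $G_1$ be the initial value of $G$ on a boundary trajectory. By \eqref{data1}, $|G_1|\sim1$ and $|\arg G_1|\le\pi-2/K_0$. For small $\de_0$ it follows that
\be\label{Gamma}
\Gamma=G_1^{-1}-1+O_K(\de_0),\qquad|t+\Gamma|\ge t/C(K_0).
\ee
Since $|\pa_y\chi_\al|\lesssim_K\de/t$, we obtain $|\chi_\al|_0\lesssim_Kt^{-2}$ in the whole strip.

\smallskip
\emph{High norms.} On each interval $[t_0,2t_0]$ with $t_0=2^j$, replace $(t,F)$ by $(t/t_0,t_0F)$ and apply Proposition~\ref{P.energy} with $m=1$. After this rescaling $B$, $\Pi$, $\beta$ and $E_l$ are bounded in terms of $K$, and $\de+|\chi_\al|_0\lesssim_K1/t_0$. So $E+C_N$ grows on the interval at most by a factor $C(K)e^{C_N/t_0}$. The product of the factors $e^{C_N/t_0}$ converges. With Lemma~\ref{L.Pc} we conclude that
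$$\|tF\|_N+\|\theta\|_N+\|L_w\|_{N-1}+\|t^2\nd^{\le2}P\|_{N-1}+\|t\nd^{\le2}c\|_{N-1}\le C_Nt^{C_0}.$$
Here $C_0$ depends only on $K$. The constant $C_N$ also depends on $N$ and on finitely many $K_k$, but not on $\de_0$.

\smallskip
\emph{Low norms.} We interpolate between these bounds and the pointwise ones. Given $\varepsilon>0$, we can choose $N$ so that, on the boundary,
$$|tF|_7+|\theta|_7+|L_w|_7+|t^2P_y|_7\le C_Nt^\varepsilon,\qquad|tc_y|_7\le C_N\de^{1-\varepsilon}t^\varepsilon .$$
For a small absolute $\varepsilon$ and then small $\de_*$, this gives
$$|\de G^{-2}(P_{\al y}+L_\al P_y)|_5+|c_y|_5\le t^{-3/2}\qquad\text{on }y=\pm1 .$$
Differentiate the first equation of \eqref{free} $j$ times, for $j=1,\dots,4$ in turn. Along trajectories we get a linear equation for $\pa_\al^j\Gamma$ with coefficient $-j\chi_\al$. Its source involves $\Gamma$ only through derivatives of order less than $j$. By \eqref{Gamma} and induction, the coefficient and the source are $O(t^{-3/2})$. Hence $|\Gamma|_4\le C$ and $|\chi_\al|_4+|G_\al|_3\le Ct^{-3/2}$, where $C$ depends only on $K_0,\dots,K_4$. The third equation of \eqref{free} gives $|L_\al|_3\le C$ in the same way.

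Finally, $D_t\theta=\Im(t+\Gamma)^{-1}$. By \eqref{Gamma}, $\theta(t)$ differs by $O_K(\de_0)$ from the argument of
$$Z_\al(1)\big(1+(t-1)G_1\big)=Z_\al(1)+(t-1)v_\al(1).$$
Both vectors on the right lie in the convex sector of \eqref{data1}. So $|\theta|\le\pi/2-1/(2K_0)$ on the boundary if $\de_*$ is small.

We have $t\bar F=te^{2i\theta}/(t+\Gamma)$ on the boundary, and the maximum principle extends all these bounds to the strip. The left-hand side of \eqref{boot1} is therefore at most a constant independent of $K$. Taking $K$ to be twice this constant closes the argument. Theorem~\ref{T.local} and Corollary~\ref{C.crest} give global existence as a crested drop. Boundary arclength grows by the factor $\exp\int\Re G\sim t$. Since $t|F_\pm|\to1$ by \eqref{Gamma}, the formula for the angles follows from \eqref{integrals}.
\end{proof}

\section{The singularity formation theorem}\label{S.blowup}

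In this section $\de\equiv1$ and the initial time is $t=0$. We rotate the drop so that initially $\theta\to0$ as $\al\to+\infty$ on $\Rbb$. The crest at $+\infty$ follows the wedge solution \eqref{ode}, and we write
$$g:=\pi/2-\Theta,\qquad g_0:=g(0),\qquad S:=|F_*| .$$

\begin{theorem}\label{T.blowup}
Let $(K_k)_{k\ge0}$ be a sequence of constants, $K_k\ge1$. There is $g_*>0$, depending on finitely many of them, with the following property. Suppose that a crested drop has $0<g_0\le g_*$ and satisfies, for all $k\ge0$,
\be\label{data2}
\begin{gathered}
|L_w|_k+|F|_k\le K_k,\qquad|\theta|\le\frac\pi2-\frac1{K_0},\qquad\Re F\le-\frac1{K_0},\\
|\pa_\al^{k+1}F|+|\pa_\al^{k+1}\theta|\le K_ke^{-\al/K_0}\ \ (\al\ge0),\qquad|\Re L_w|\le\frac\pi4-\frac1{K_0}\ \ (\al\le-K_0).
\end{gathered}
\ee
Let $T\sim g_0$ be the time at which the solution of \eqref{ode} reaches $\Theta=\pi/2$. Then the solution exists and is a crested drop on $[0,T)$, and
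$$\frac\pi2-\Theta_+(t)\sim g_0\Big(1-\frac tT\Big)^{2/3},\qquad\|\nabla v(t)\|_{L^\infty}\sim\Big(1-\frac tT\Big)^{-1/3}.$$
On $[0,T)$ we have $|\theta|\le\pi/2-1/(2K_0)$, the norm $|L_w|_3$ is bounded, and $\nabla v$ is bounded outside any neighborhood of this crest.
\end{theorem}

\begin{remark}
The decay in \eqref{data2} says that the data approach a wedge like a power of the distance to the corner. An example is $F=-1$, that is, $v=(-x_1,x_2)$, with
$$L=\frac\pi8w-\Big(\frac{3\pi}8-\frac{g_0}2\Big)\log(1+e^w).$$
The hypotheses are again stable under small perturbations, after enlarging the $K_k$.
\end{remark}

\subsection{The bootstrap assumptions}

For small $g_0$, equation \eqref{ode} shows that $\Re f$ is negative and decreasing, and \eqref{integrals} shows that $\Im f$ is bounded. Hence
\be\label{wedge}
S^2\sim g_0/g,\qquad-g'\sim S,\qquad g\sim g_0(1-t/T)^{2/3},\qquad T\sim g_0,\qquad\theta_*=O(g_0^2).
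\ee
A tilde will denote the difference between the solution and the wedge, and a star the value of a quantity on the wedge. We isolate the part of the pressure that larger scales produce through the first mode of \eqref{green}:
\begin{gather*}
A(\al):=\int_{-\infty}^\al e^{\psi(\al')-\psi(\al)}\om(\al')\,d\al',\qquad\psi(\al):=\frac{\pi\al}2+2\Re L(\al),\\
\om(\al):=\frac2\pi\int_{-1}^1|F(\al+iy)|^2e^{2\Re L(\al+iy)-2\Re L(\al)}\cos\frac{\pi y}2\,dy .
\end{gather*}
On the wedge, $\psi_\al=g$, $\om_*=8S^2/\pi^2$ and $A_*=\om_*/g$.

We shall choose a small $\eta$ and a large $M$, then $N$, and finally $g_*$. Fix $t_1<T$, and take $R$ so that $Rg(t_1)$ is large in terms of $M$ and the $K_k$. With $\al^+:=\max(\al,0)$, set
$$\hat\al:=\min(\al^+,R),\qquad\xi:=g\hat\al,\qquad m:=e^{-\xi/2},\qquad h:=\frac m{1+\xi},\qquad B:=Sg^{-1/10}.$$
On an initial subinterval of $[0,t_1]$ we assume that
\begin{gather}
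-Mm\le A/A_*-1\le\eta m,\label{B1}\\
|\pa_\al^j\tilde F|\le Bm,\qquad|\pa_\al^j\chi_\al|\le B\qquad(0\le j\le5).\label{B2}
\end{gather}
The truncation at $R$ serves only to keep $m$ bounded below, so that the best constants in these inequalities are continuous in time.

Constants $C$ depend only on a fixed finite number of the $K_k$. We write $o(1)$ for a quantity that tends to zero with $g_0$, uniformly in $w$, $t$ and $R$, once $\eta$, $M$, $N$ are fixed. We write $\ef$ for any function bounded by $Ce^{-\al^+/C}$. By \eqref{wedge},
\be\label{small}
\int_0^TB^2dt=o(1),\qquad B^2=o(1)A_*,\qquad gB=o(1)|g'| .
\ee

\subsection{Pointwise estimates}

\begin{lemma}\label{L.geom}
Along any trajectory, $L$ and $\la$ change by $o(1)$, and
\be\label{ints}
\int_0^tSm\,dt'\lesssim\frac m{1+\hat\al},\qquad\int_0^tA_*m\,dt'\lesssim Sh,
\ee
where the right-hand sides are evaluated at time $t$. Moreover $|\nd^{\le4}\tilde\theta|\le(\ef+o(1))m$.
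\end{lemma}

\begin{proof}
By \eqref{B2} and \eqref{chi}, $|\Re\chi|\lesssim B(1+|\al|)$. So $\al$ changes by $o(1)(1+|\al|)$ along trajectories, and
\be\label{Dxi}
D_t\xi\le\tfrac34g'\hat\al+CgB .
\ee
For $t'\le t$ this gives $m(t')\lesssim e^{-(g(t')-g(t))\hat\al(t)/4}\,m(t)$. Using $g$ as the variable of integration and \eqref{wedge}, we obtain \eqref{ints}.

On the boundary $D_t\tilde\theta=\Im\tilde G$. Hence $U:=\sum_{j\le5}|\pa_\al^j\tilde\theta|$ satisfies $D_tU\lesssim B(m+U)(1+U)^5$. Initially $U\le\ef$, so $U\le(\ef+o(1))m$ by \eqref{small}. The bound in the strip follows because $\tilde\theta$ is bounded and harmonic, and the Poisson kernel decays like $e^{-\pi|\al|/2}$. Finally, $D_tL$ and $D_t\la$ are $O(B)$.
\end{proof}

In particular \eqref{H1} holds with a fixed $K$ and a suitable $\Pi$, and $|\theta|\le\pi/2-1/(2K_0)$. We also have
\be\label{psi}
|\psi_\al|\le\ef+o(1)\quad\text{on }\Rbb,\qquad K_0^{-1}\le\psi_\al\le\pi-K_0^{-1}\quad\text{for }\al\le-2K_0 .
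\ee
As $\om\lesssim B^2$, it follows that
\be\label{Acrude}
A(\al)\lesssim B^2(1+\al^+)e^{o(1)\al^+}.
\ee

\begin{lemma}\label{L.F}
We have $|D_tF|\lesssim A+B^2$, $\Re F\le-1/(2K_0)$ and
\be\label{Feq}
D_t\tilde F=-\frac{\pi^2}8(A-A_*)+o(1)A_*m .
\ee
Furthermore, $\rho(1+A)\lesssim P\lesssim\rho(A+B^2)$ and $|P_\al|\lesssim MA_*m$.
\end{lemma}

\begin{proof}
Fix $\al_0$. On $Q_{\al_0}$, define $r$ by
\be\label{split}
P(w)\,e^{2\Re L(w)-2\Re L(\al_0)}=A(\al_0)\Re e^{-\pi(w-\al_0)/2}+r(w).
\ee
Then $r$ vanishes at $y=\pm1$ and $-\Delta_\de r=s$, where $s:=2|F|^2e^{2\Re L-2\Re L(\al_0)}$. The function $r$ is the integral of $s$ against $\Gcal$, with the first mode removed for $\al'<\al_0$. This kernel decays like $e^{-\pi|\al'-\al_0|}$ to the left and like $e^{-\pi|\al'-\al_0|/2}$ to the right. By \eqref{psi}, its product with $e^{2\Re L(w')-2\Re L(\al_0)}$ decays exponentially at a rate independent of $g$. The same is true on the wedge.

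Next, $\big||F(w')|^2-S^2\big|\lesssim B^2m(\al')$, and $m(\al')\le e^{g|\al'-\al_0|}m(\al_0)$. By Lemma~\ref{L.geom}, the exponents in $s$ and $s_*$ differ by at most $C(1+|\al'-\al_0|)e^{g|\al'-\al_0|}m(\al_0)$. Integration and Schauder estimates therefore give
$$|\nd^{\le2}r|\lesssim B^2,\qquad|\nd^{\le2}\tilde r|\lesssim B^2m\qquad\text{on }\al=\al_0 .$$
The bounds for $P$ from above and for $P_\al=\tilde P_\al$ follow from \eqref{split} and \eqref{B1}.

Inserting \eqref{split} in \eqref{sys} gives, on $\al=\al_0$,
\begin{gather*}
D_tF=-AH-2e^{-2L+2\Re L(\al_0)}(r_{ww}-L_wr_w),\\
H:=\frac\pi2\Big(\frac\pi2+L_w\Big)e^{-2L+2\Re L(\al_0)-i\pi y/2}.
\end{gather*}
Here $H_*=\pi^2/8+o(1)$ and $|\tilde H|\le(\ef+o(1))m$. Subtracting the same identity for the wedge, we get
$$D_t\tilde F=-(A-A_*)H_*-A\tilde H+O(B^2m).$$
Since $A\le2A_*$, and $A\ef\lesssim B^2$ by \eqref{Acrude}, this proves \eqref{Feq}.

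For $\al\ge C$ we have $\Re H>0$, and for $\al\le C$ we have $A\lesssim B^2$. So $\Re D_tF\le CB^2$ everywhere, and \eqref{small} gives the bound on $\Re F$. The lower bound for $P$ now follows from \eqref{greenb}.
\end{proof}

The next lemma is the one-sided comparison with the wedge. Its margin comes from the fact that the drop, being finite, lacks the pressure that the wedge receives from $\al'<0$.

\begin{lemma}\label{L.A}
If $\eta$ is small and $M$ is large, \eqref{B1} holds with $\eta/2$ and $M/2$ in place of $\eta$ and $M$. Moreover $|\tilde F|\lesssim MSm$ and
\be\label{moment}
\int_{-\infty}^\al(\al-\al')e^{\psi(\al')-\psi(\al)}\om(\al')\,d\al'\le C(M)\frac{A(\al)}g .
\ee
\end{lemma}

\begin{proof}
We integrate \eqref{Feq} along trajectories, using \eqref{B1} and \eqref{ints}:
$$\Re\tilde F\ge-C\eta Sh-\ef,\qquad|\tilde F|\le CMSh+\ef,\qquad|\Im\tilde F|\le o(1)Sm+\ef .$$
As $\Re F<0$, a positive value of $\Re\tilde F$ can only decrease $(\Re F)^2$. With Lemma~\ref{L.geom} we obtain
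\be\label{omega}
1-CMh-\ef-o(1)m\le\om/\om_*\le1+C\eta h+\ef+o(1)m .
\ee

On the boundary $y=\si=\pm1$, the wedge has $e^{-2i\theta}=i\si+o(1)$. So \eqref{bdry} gives
$$D_t(\si\tilde\theta)=\Re\tilde F+O\big(SM\ef+o(1)Sm\big).$$
The Cauchy--Riemann equations and the Poisson formula give
$$\psi_\al-g=2\tilde\theta_y|_{y=0}=k*\big(\tilde\theta|_{y=1}-\tilde\theta|_{y=-1}\big),\qquad k(\al):=\frac\pi4\operatorname{sech}^2\frac{\pi\al}2 .$$
The kernel $k$ is positive, so it preserves one-sided bounds. Using \eqref{ints} again,
\be\label{gap}
-\frac{C\eta m}{1+\hat\al}-\ef\le\psi_\al-g\le\frac{CMm}{1+\hat\al}+\ef .
\ee

For $0\le\al'\le\al$ put $x:=g\al$, $x':=g\al'$ and $d:=x-x'$. Let $\Lambda:=\log(2/(x'+g))$ if $x'<1$, and $\Lambda:=0$ otherwise. The definitions give
$$\int_{\al'}^\al\frac m{1+\hat\al}\lesssim(d+\Lambda)h(\al'),\qquad m(\al')\le e^{d/2}m(\al),\qquad h(\al')\le(1+d)e^{d/2}h(\al).$$

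\emph{Upper bound.} For small $\eta$, \eqref{omega} and \eqref{gap} imply
\be\label{kernel}
e^{\psi(\al')-\psi(\al)}\frac{\om(\al')}{\om_*}\le e^{-d}+e^{-7d/8+\Lambda/2}\Big(C\eta(1+d+\Lambda)h(\al')+\ef(\al')+o(1)m(\al')\Big).
\ee
We integrate over $0<x'<x$. The term with $\ef$ contributes $O(g^{1/2}e^{-7x/8})=o(1)m$. The region $\al'<0$ contributes the same to $A/A_*$, because $A(0)\lesssim\om_*$ and $e^{\psi(0)-\psi(\al)}\lesssim g^{-1/2}e^{-7x/8}$. Thus, for $\al\ge0$,
$$A/A_*\le1-e^{-x}+\frac{C_1\eta m}{1+\xi}+o(1)m,$$
with $C_1\ge1$ independent of $\eta$ and $M$. If $\xi\ge4C_1$, the right-hand side is at most $1+\eta m/2$. If $\xi<4C_1$, then $x=\xi$ by the choice of $R$, and the same holds once $C_1\eta\le e^{-4C_1}$. For $\al\le0$ we have $A=o(1)A_*$ by \eqref{Acrude}.

\emph{Lower bound.} For $x\ge1$, keep only $x'\ge1$ in the integral defining $A$, and use $e^{-z}\ge1-z$. The other halves of \eqref{omega} and \eqref{gap} give
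$$A/A_*\ge1-e^{1-x}-\frac{C_1Mm}{1+\xi}-o(1)m,$$
where we may use the same $C_1$. For $\xi\ge4C_1$ this is at least $1-Mm/2$ if $M\ge16$. For $\xi<4C_1$ it suffices to use $A\ge0$ and to take $M\ge2e^{2C_1}$.

\emph{The first moment.} If $\xi\ge2\log2M$, then $A\ge A_*/2$, and \eqref{kernel} and \eqref{psi} bound the integral in \eqref{moment} by $CA_*/g$. Otherwise $\al\le(2\log2M)/g$. With $a:=\min(\al,0)$ we then have $\al-\al'\le C(M)/g+(a-\al')^+$. By \eqref{psi} and $1\lesssim\om\lesssim S^2\lesssim1/g$,
$$\int_{-\infty}^a(a-\al')e^{\psi}\om\,d\al'\lesssim\frac{e^{\psi(a)}}g\lesssim\frac1g\int_{-\infty}^ae^\psi\om\,d\al' .$$
This proves \eqref{moment}.
\end{proof}

\subsection{End of the proof}

\begin{lemma}\label{L.DtP}
We have $|D_tP|\le C(M)(S/g)P$.
\end{lemma}

\begin{proof}
In the physical variable $z$ we have $[D_t,\pa_z]=-F\pa_{\bar z}$, $p_{z\bar z}=-|F|^2/2$ and $D_tF=-2p_{zz}$. These give $(D_tp)_{z\bar z}=-D_t|F|^2$. The function $D_tp$ vanishes on the boundary and, as in Lemma~\ref{L.RT}, it is represented by the Green function. By Lemmas~\ref{L.F} and~\ref{L.A}, $1\lesssim|F|\lesssim MS$ and $\big|D_t|F|^2\big|\lesssim B^2|F|^2+MSA$. Hence
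$$|D_tp|\lesssim B^2p+MS\rho\int e^{-\pi|\al-\al'|/2}A(\al')e^{2\Re L(\al')}d\al' .$$
By the definition of $A$ and Fubini's theorem, the last integral is at most
$$C\int\big(1+(\al-\al')^+\big)e^{-\pi|\al-\al'|/2}\om(\al')e^{2\Re L(\al')}d\al' .$$
By \eqref{greenb} and \eqref{moment}, this is at most $C(M)p/(g\rho)$. Finally, $D_tP/P=D_tp/p-2\Re D_tL$ and $B^2\lesssim S/g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.blowup}]
At $t=0$, \eqref{B2} holds with a margin because $g_0^{-1/10}$ is large. Estimates \eqref{omega} and \eqref{gap} hold at $t=0$ by \eqref{data2}, so \eqref{B1} holds with a margin as well. In view of Lemma~\ref{L.A}, it remains to improve \eqref{B2}.

We apply Proposition~\ref{P.energy} with the weight $m$ and with $\Pi:=A_*g^{-2/5}$. Then $B^4+|P|_0\lesssim\Pi$ and
$$\int_0^T\big(\sqrt\Pi+B\big)dt\lesssim\int_0^{g_0}g^{-7/10}dg=o(1).$$
By \eqref{psi}, $A(\al)\lesssim(A(\al')+B^2)e^{|\al-\al'|/2}$. With Lemma~\ref{L.F}, this gives the first condition in \eqref{H2}. The other conditions hold with $\beta=C(M)|g'|/g$, by Lemma~\ref{L.DtP}, \eqref{wedge} and the computation leading to \eqref{Dxi}. We also have $E_l\lesssim MA_*$ and $E(0)\le C_N\Pi(0)$. Gronwall's inequality therefore gives
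$$E(t)\le C_Ng^{-C_0},$$
where $C_0$ is independent of $N$, and neither constant depends on $g_0$ or $R$. By \eqref{lower}, $\|\nd^{\le1}\chi_\al\|_{N-1}$ obeys a bound of the same form.

Lemma~\ref{L.A} gives $|\tilde F|\lesssim MSm$. By \eqref{chi} and the gradient estimate for $c$, it also gives $|\chi_\al|\lesssim MS$. We interpolate on each box. If $N$ is large in terms of $C_0$, then
$$m^{-1}|\pa_\al^j\tilde F|+|\pa_\al^j\chi_\al|\le C_NSg^{-1/20}\le B/2\qquad(j\le5),$$
provided that $g_*$ is small. This improves \eqref{B2}.

These estimates bound the norms in Theorem~\ref{T.local} on $[0,t_1]$. By \eqref{psi} and \eqref{gap}, condition \eqref{acute} holds there with $\mu\ge g(t_1)/4$ and a fixed large $\ell$. The solution therefore exists up to $t_1$, and $t_1<T$ was arbitrary. It remains a crested drop by Corollary~\ref{C.crest}. Since $S\le|F|_0\lesssim MS$, the two rates follow from \eqref{wedge}. The bounds on $\theta$ and $L_w$ come from Lemma~\ref{L.geom}. On any region $\al\le\al_1$, Lemma~\ref{L.F} and \eqref{Acrude} give $|D_tF|\le C(\al_1)B^2$, which is integrable up to $T$. So $\nabla v$ is bounded away from the crest.
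\end{proof}

\end{document}
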